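\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Lag}{\mathsf L}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{example*}{Example}

\title[Counting totally real and totally $p$-adic numbers]{Energy integrals and the number of \\ totally real and totally $p$-adic numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the algebraic numbers of all degrees which have Mahler measure at most $T$ and satisfy given splitting conditions. There are $\exp((1+o(1))(\log T)^2/2I)$ of them, where $I$ is the sum of the local minimal energies of Fili and Petsche. Almost all of them have height $I+o(1)$ and are equidistributed for the energy-minimizing measures. We also show that there are $\exp(T^2/4e^2+O(T\log T))$ totally positive algebraic integers of trace at most $T$.
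\end{abstract}

\maketitle

\section{Introduction}

\subsection{Local energies and global counting}
On the projective line over a valued field, put
\[
\delta(x,y)=\frac{|x-y|}{\max\{1,|x|\}\max\{1,|y|\}},
\]
extended to the point $\infty$ by continuity. The potential and the energy of a Borel probability measure $\nu$ are
\[
p_\nu(x)=\int-\log\delta(x,y)\,d\nu(y),\qquad I(\nu)=\int p_\nu\,d\nu .
\]
Fili and Petsche \cite{FP} proved that for each place $v$ of $\QQ$ exactly one such measure $\mu_v$ on $\PP^1(\QQ_v)$ has least energy. They found the minima to be
\[
I_p=\frac{p\log p}{p^2-1},\qquad I_\infty=\frac{7\zeta(3)}{2\pi^2}.
\]

Fix a finite nonempty set $S$ of places of $\QQ$, and write $I_S=\sum_{v\in S}I_v$. Let $L_S$ be the field of algebraic numbers whose minimal polynomials split over $\QQ_v$ for every $v\in S$. For $\alpha\in L_S$, let $[\alpha]_v$ be the uniform probability measure on the conjugates of $\alpha$ in $\PP^1(\QQ_v)$. Sharpening a theorem of Bombieri and Zannier \cite{BZ}, Fili and Petsche showed that the absolute logarithmic Weil height satisfies
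\begin{equation}\label{FPbound}
\liminf_{\alpha\in L_S}h(\alpha)\geq\tfrac12I_S .
\end{equation}
Consequently, although $L_S$ has infinite degree, only finitely many of its elements have Mahler measure $M(\alpha)=\exp([\QQ(\alpha):\QQ]h(\alpha))$ below a given bound. One may therefore ask for $L_S$ the questions which Schanuel's theorem and its refinements answer for a number field: how many such elements are there, and how are they distributed? Our first main result says that the local minimization problem governs both answers.

\begin{thm}\label{MainThm}
Let $A_S(T)=\{\alpha\in L_S: M(\alpha)\leq T\}$, and let $T\to\infty$.
\begin{itemize}
\item[{\bf (a)}] We have
\[
\log|A_S(T)|=\frac{(\log T)^2}{2I_S}+O(\log T\log\log T).
\]
\item[{\bf (b)}] All but a proportion $o(1)$ of the elements of $A_S(T)$ satisfy
\[
h(\alpha)=I_S+O\Big(\sqrt{\log\log T/\log T}\Big).
\]
\item[{\bf (c)}] Given $v\in S$ and a weak neighborhood $\mathcal U$ of $\mu_v$, there is $c>0$ such that the proportion of $\alpha\in A_S(T)$ with $[\alpha]_v\notin\mathcal U$ is $O(\exp(-c(\log T)^2))$.
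\end{itemize}
\end{thm}

In \S\ref{GlobalSect} we prove this over any number field, with arbitrary finite Galois extensions prescribed at the finite places of $S$.

\begin{example*}
The number of totally real algebraic numbers of Mahler measure at most $T$ is
\[
\exp\bigg(\Big(\frac{\pi^2}{7\zeta(3)}+o(1)\Big)(\log T)^2\bigg),\qquad \frac{\pi^2}{7\zeta(3)}=1.1729\ldots
\]
Almost all of them have height close to $0.4262\ldots$, and their conjugates follow the density $\frac{1}{\pi^2x}\log\big|\frac{x+1}{x-1}\big|$. For numbers which are also totally $2$-adic, the constant in the exponent drops to $0.5628\ldots$ and the typical height rises to $0.8883\ldots$
\end{example*}

The global equidistribution statement in \cite{FP} is conditional on the existence of a sequence attaining \eqref{FPbound}. Theorem~\ref{MainThm} gives equidistribution unconditionally, at twice that height. The factor of two cannot be removed.

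\begin{cor}\label{HeightCor}
Let $B$ be a real number. There is a sequence $\alpha_k\in L_S$ with $h(\alpha_k)\to B$ and $[\alpha_k]_v\to\mu_v$ for all $v\in S$ if and only if $B\geq I_S$.
\end{cor}

In particular the limit infimum in \eqref{FPbound} is at most $I_S$. For $\infty\notin S$ this is smaller than Fili's upper bound $\sum_{p\in S}\log p/(p-1)$ from \cite{Fili}. We do not determine the limit infimum itself. It can be carried by atypical numbers, as Smyth's totally real sequence \cite{Smyth} with heights tending to $0.2732\ldots$ shows.

Algebraic numbers of fixed degree and large height were counted by Masser and Vaaler \cite{MV}, using the volume computations of Chern and Vaaler \cite{CV}. In Theorem~\ref{MainThm} the degree is of the order of $\log T$, and the closest earlier work grew out of Smith's description \cite{Smith} of the limiting distributions of conjugate algebraic integers. Orloski and Talebizadeh Sardari \cite{OS} gave a quantitative form of that theory, counting the algebraic integers of large degree with a prescribed archimedean distribution. Related existence theorems and their applications to essential minima appear in \cite{BMQS,QY}. Without splitting conditions, growth of order $\exp(c(\log T)^2)$ occurs in Moriwaki's estimates \cite{Moriwaki} for the number of cycles on an arithmetic surface.

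What we need is a count of non-integral numbers, with conditions at several places, which is uniform in the degree and the height. This is Theorem~\ref{FixedDegreeThm}. For the upper bound we sort the minimal polynomials into a small number of adelic boxes. Any box that occurs contains a full set of independent lattice points, supplied by the inverse different, so its volume controls the number of its lattice points. The use of duality to control successive minima in lattices of polynomials is modeled on \cite{Smith}. For the lower bound we perturb a polynomial with well-spaced roots, as Robinson \cite{Robinson} did over $\RR$ and Rumely \cite{Rumely} did over $p$-adic fields.

\subsection{Totally positive integers of bounded trace}
The same method applies to the objects of the Schur--Siegel--Smyth trace problem. Let $\rho$ be the Marchenko--Pastur measure of mean $e=2.718\ldots$, that is,
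\[
d\rho(x)=\frac{1}{2\pi e}\sqrt{\frac{4e-x}{x}}\,dx,\qquad 0<x<4e.
\]

\begin{thm}\label{TraceThm}
The number of totally positive algebraic integers of trace at most $T$ is
\[
\exp\Big(\frac{T^2}{4e^2}+O(T\log T)\Big).
\]
All but a proportion $o(1)$ of them have degree $T/e+O(\sqrt{T\log T})$ and have $[\alpha]_\infty$ in any given weak neighborhood of $\rho$.
\end{thm}

Schur's discriminant argument \cite{Schur} gives the asymptotic lower bound $\sqrt e$ for the ratio of trace to degree. The typical ratio is the square of this bound, just as the typical height in Theorem~\ref{MainThm} is twice the bound \eqref{FPbound}. The main term in Theorem~\ref{TraceThm} is what one would expect from \cite{OS} after optimizing over the degree and the distribution. Our proof is independent of that work and gives the stated error term.

\section{Local interpolation}\label{LocalSect}

\subsection{Well-distributed nodes}
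Let $K_v$ be a completion of a number field, and put $d_v=[K_v:\QQ_v]$. All absolute values extend the usual one on $\QQ_v$. Let $L/K_v$ be a finite Galois extension with group $\Gamma$.

If $L\neq\CC$, let $\mu$ be the unique probability measure of least energy on $\PP^1(L)$, and put $I=I(\mu)$. By \cite[Theorem 1]{FP}, for $L=\RR$ the measure $\mu$ has the density given in the example above and $I=7\zeta(3)/2\pi^2$. For $L$ non-archimedean, $\mu$ is the $\mathrm{PGL}_2(\Ocal_L)$-invariant measure, and in our normalization
\begin{equation}\label{LocalEnergy}
I=\frac{q}{q^2-1}\cdot\frac{\log p}{e(L/\QQ_p)},
\end{equation}
where $q$ is the order of the residue field of $L$. If $L=\CC$, let $\mu$ be the Haar measure on the unit circle, and put $I=I(\mu)=0$.

Write $B(z,t)=\{y\in\PP^1(L):\delta(z,y)\leq t\}$. A $\Gamma$-invariant probability measure $\sigma$ on $\PP^1(L)$ will be called \emph{regular} if $\sigma(B(z,t))=O(t^{1/2})$ uniformly in $z$. When $L=\CC$ we require in addition that $\sigma=\mu$. In all cases $\mu$ is regular. Put $\delta_\eta=\max\{\delta,\eta\}$. For regular $\sigma$ we have
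\begin{equation}\label{Truncation}
p_\sigma(z)+\int\log\delta_\eta(z,y)\,d\sigma(y)=\int_0^\eta\sigma(B(z,t))\frac{dt}{t}=O(\eta^{1/2}),
\end{equation}
so $p_\sigma$ is continuous. Moreover
\begin{equation}\label{ConstantPotential}
p_\mu(z)=I\qquad\text{for all }z\in\PP^1(L).
\end{equation}
For $L=\CC$ this is Jensen's formula. In the other cases it is shown outside a finite set in the proof of \cite[Theorem 1]{FP}, and continuity does the rest.

In this section implied constants may depend on $L/K_v$ and $\sigma$.

\begin{lemma}\label{NodeLemma}
Let $\sigma$ be regular. There is $A\geq2$ with the following property. For every $n\geq2$ there is a $\Gamma$-stable set of nodes $\{x_0,\dots,x_n\}\subset L$ with $x_0\in K_v$ such that, for $\eta=n^{-A}$,
\begin{itemize}
\item[{\bf (a)}] $\delta(x_i,x_j)\geq\eta$ whenever $i\neq j$;
\item[{\bf (b)}] $\sum_i-\log\delta_\eta(z,x_i)=n\,p_\sigma(z)+O(\log n)$ for all $z\in\PP^1(L)$;
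\item[{\bf (c)}] $\sum_{i<j}-\log\delta(x_i,x_j)=\frac12n^2I(\sigma)+O(n\log n)$.
\end{itemize}
\end{lemma}

\begin{proof}
We first construct nodes satisfying (a) and
\begin{equation}\label{Discrepancy}
\#\{i:x_i\in B(z,t)\}=n\,\sigma(B(z,t))+O(1)\qquad\text{for all }z,t.
\end{equation}

For $L=\CC$ take the $(n+1)$-th roots of unity, with $x_0=1$. For $L=\RR$ choose $x_i$ with $\sigma((-\infty,x_i])=(i+\frac12)/(n+1)$. In both cases the nodes cut a circle carrying $\sigma$ into arcs of equal mass, and $B(z,t)$ meets that circle in a bounded number of arcs. This gives \eqref{Discrepancy}, and regularity gives $\delta(x_i,x_j)\gg n^{-2}$.

Now let $L$ be non-archimedean with uniformizer $\varpi$, and put $r=\lfloor n/|\Gamma|\rfloor$. Call $B(z,|\varpi|^j)$ a ball of level $j$. Let $J$ be the first level at which all balls satisfy $r\sigma(B)\leq1$. We assign to each ball $B$ of level at most $J$ an integer
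\[
r_B\in\{\lfloor r\sigma(B)\rfloor,\lceil r\sigma(B)\rceil\},
\]
additively under subdivision. This can be done level by level, since $r_B$ lies between the sum of the floors and the sum of the ceilings attached to the balls into which $B$ divides. At level $J$ we have $r_B\in\{0,1\}$, and regularity gives $\mu(B)\geq n^{-O(1)}$.

Begin with the nodes $0,1,\dots,n-r|\Gamma|$, of which there are between $1$ and $|\Gamma|$. Then, for each ball $B$ of level $J$ with $r_B=1$ in turn, choose a finite point $x\in B$ and adjoin its $\Gamma$-orbit. We require $x$ to be at distance at least $\eta$ from the earlier nodes and from $\gamma x$ for all $\gamma\neq1$.

The first requirement excludes a set of $\mu$-measure $O(n\eta)$. The second excludes a set of measure $O(\eta)$. Indeed, on $\Ocal_L$ this holds because $x\mapsto x-\gamma x$ is a nonzero $\QQ_p$-linear map, and the complement is handled by $x\mapsto1/x$. So the choice is possible if $A$ is large, and (a) holds. Every ball $B$, of any level, contains $r\sigma(B)+O(1)$ of the $r$ chosen points. Since $\Gamma$ preserves $\delta$ and $\sigma$, we obtain \eqref{Discrepancy}.

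In every case $\delta\leq2$, and
\[
-\log\delta_\eta(z,y)=-\log2+\int_\eta^2\mathbf 1_{B(z,t)}(y)\,\frac{dt}{t}.
\]
Thus (b) follows from \eqref{Discrepancy} and \eqref{Truncation}. By (a) and (b),
\begin{equation}\label{AtNode}
\sum_{j\neq i}-\log\delta(x_i,x_j)=n\,p_\sigma(x_i)+O(\log n).
\end{equation}
Integrating (b) against $\sigma$ and using \eqref{Truncation} gives $\sum_ip_\sigma(x_i)=nI(\sigma)+O(\log n)$. Summing \eqref{AtNode} over $i$ now proves (c).
\end{proof}

\subsection{Boxes of polynomials}
For a polynomial $G$ of degree at most $n$, put $\|G(z)\|=|G(z)|/\max\{1,|z|\}^n$. If $F=a\prod_{j=1}^n(x-\alpha_j)$, let $M_v(F)=|a|\prod_j\max\{1,|\alpha_j|\}$. In the non-archimedean case this is the largest absolute value of a coefficient of $F$. We have
\begin{equation}\label{Factorization}
\|F(z)\|=M_v(F)\prod_{j=1}^n\delta(z,\alpha_j).
\end{equation}

Take nodes as in Lemma~\ref{NodeLemma}, and positive numbers $r_0,\dots,r_n$ which agree on conjugate nodes. They define a \emph{box}
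\[
\Bcal(r_0,\dots,r_n)=\{G\in K_v[x]:\ \deg G\leq n,\ \|G(x_i)\|\leq r_i\text{ for all }i\}.
\]
We write $\Bcal(r)$ when all the radii equal $r$. Volumes are computed in the coefficients of $G$, using Lebesgue measure or the Haar measure which gives $\Ocal_{K_v}$ mass one.

\begin{lemma}\label{VolumeLemma}
We have
\[
\frac1{d_v}\log\vol\Bcal(r_0,\dots,r_n)=\sum_i\log r_i+\frac12n^2I(\sigma)+O(n\log n).
\]
\end{lemma}

\begin{proof}
Evaluation at one node from each $\Gamma$-orbit is a $K_v$-linear isomorphism onto a product of fields between $K_v$ and $L$. Fix a basis of each of the finitely many such fields. The determinant of the evaluation map then has absolute value
\[
e^{O(n)}\prod_{i<j}|x_i-x_j|=e^{O(n)}\prod_{i<j}\delta(x_i,x_j)\prod_i\max\{1,|x_i|\}^n.
\]
The image of the box is a product of discs, of volume $e^{O(n)}\prod_i(r_i\max\{1,|x_i|\}^n)^{d_v}$. Now apply Lemma~\ref{NodeLemma}(c).
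\end{proof}

\begin{lemma}\label{SplitLemma}
Suppose that $L\neq\CC$ and $\sigma=\mu$. For all $n\geq2$ and $r>0$ there is $F_0\in K_v[x]$ of degree $n$ such that every polynomial $F\in F_0+\Bcal(r)$ of degree $n$ splits over $L$ and satisfies
\[
\log M_v(F)\leq\log r+nI+O(\log n).
\]
\end{lemma}

\begin{proof}
Put $\Pi_i(z)=\prod_{j\neq i}\delta(z,x_j)$. By \eqref{ConstantPotential} and \eqref{AtNode} we have $\Pi_i(x_i)\geq e^{-nI}n^{-O(1)}$. For $G\in\Bcal(r)$, Lagrange interpolation therefore gives
\begin{equation}\label{Lagrange}
\|G(z)\|\leq\sum_i\|G(x_i)\|\frac{\Pi_i(z)}{\Pi_i(x_i)}\leq n^{O(1)}re^{nI}\max_i\Pi_i(z)
\end{equation}
for all $z\in\PP^1(\overline L)$. Let $F_0=a\prod_{j=1}^n(x-x_j)$, with $a\in K_v$ chosen so that $M_v(F_0)\asymp n^{A'}re^{nI}$. Here $A'$ is a large constant. By \eqref{Factorization} and \eqref{Lagrange},
\begin{equation}\label{Ratio}
\frac{\|G(z)\|}{\|F_0(z)\|}\leq\frac{n^{O(1)-A'}}{\min_{i\geq1}\delta(z,x_i)}.
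\end{equation}

Choose $\eta'\in|L^\times|$ with $\eta\ll\eta'\leq\eta/10$. For $i\geq1$ let $D_i\subset\PP^1(\overline L)$ be the closed disc of radius $\eta'$ about $x_i$, in the coordinate $x$ if $|x_i|\leq1$ and in the coordinate $1/x$ otherwise. By Lemma~\ref{NodeLemma}(a) these discs are disjoint, and on their boundary circles the denominator in \eqref{Ratio} is $\gg\eta$. Fix $A'$ so large that the ratio \eqref{Ratio} is at most $1/2$ there.

Apply Rouch\'e's theorem, or its non-archimedean version, to $F=F_0+G$ or to $x^nF(1/x)$ as appropriate. It shows that $F$ has exactly one zero in each $D_i$. Since $D_i$ is stable under $\Gal(\overline L/L)$, that zero is $L$-rational. Thus $F$ splits over $L$.

On $\PP^1(L)$ we have $\Pi_i\leq e^{-nI}n^{O(1)}$ by Lemma~\ref{NodeLemma}(b), and hence $\|F\|\leq n^{O(1)}r$. Finally, \eqref{ConstantPotential} and \eqref{Factorization} give $\log M_v(F)=nI+\int\log\|F\|\,d\mu$.
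\end{proof}

\section{Global counting and equidistribution}\label{GlobalSect}

We now work over a number field $K$ of degree $D$. Let $S$ be a finite nonempty set of non-complex places of $K$. For $v\in S$ let $L_v/K_v$ be a finite Galois extension, with $L_v=\RR$ if $v$ is real. Let $L_S$ be the field of algebraic numbers whose minimal polynomials over $K$ split over $L_v$ for all $v\in S$.

Let $\Sigma$ be the union of $S$ and the archimedean places, and put $L_v=\CC$ for $v\in\Sigma\setminus S$. For $v\in\Sigma$ write $\mu_v$ and $I_v$ for the measure and energy attached to $L_v$ in \S\ref{LocalSect}; at finite places $I_v$ is given by \eqref{LocalEnergy}. Put
\[
I_S=\sum_{v\in S}d_vI_v>0.
\]
If $F\in K[x]$ is any irreducible polynomial vanishing at $\alpha$, then
\[
m(\alpha):=[K(\alpha):\QQ]\,h(\alpha)=\sum_vd_v\log M_v(F),
\]
the sum running over all places of $K$. Degrees and conjugates are now taken over $K$, and implied constants may depend on $K$, $S$ and the $L_v$. Theorem~\ref{MainThm} is the case $K=\QQ$, $L_v=\QQ_v$, $m=\log T$ of the following result.

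\begin{thm}\label{GeneralThm}
Let $N(m)$ be the number of $\alpha\in L_S$ with $m(\alpha)\leq m$. As $m\to\infty$,
\[
\log N(m)=\frac{m^2}{2I_S}+O(m\log m).
\]
All but a proportion $o(1)$ of these numbers have $h(\alpha)=I_S/D+O(\sqrt{\log m/m})$. For $v\in S$ and a weak neighborhood $\mathcal U$ of $\mu_v$, the proportion with $[\alpha]_v\notin\mathcal U$ is $O(e^{-cm^2})$ for some $c>0$.
\end{thm}

We will deduce this from estimates in each degree.

\begin{thm}\label{FixedDegreeThm}
For $n\geq2$ and $m\geq0$, let $N(n,m)$ be the number of $\alpha\in L_S$ of degree $n$ with $m(\alpha)\leq m$. There is a constant $C$ for which the following hold.
\begin{itemize}
\item[{\bf (a)}] $N(n,m)\leq\exp\big(nm-\frac12I_Sn^2+C(m+n\log n)\big)$.
\item[{\bf (b)}] If $m\geq I_Sn+C\log n$, then
\[
N(n,m)\geq\exp\big(nm-\tfrac12I_Sn^2-C(m+n\log n)\big).
\]
\item[{\bf (c)}] Let $v\in S$ and let $\mathcal U$ be a weak neighborhood of $\mu_v$. There are $c,C'>0$ such that at most
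\[
\exp\big(nm-(\tfrac12I_S+c)n^2+C'(m+n\log n)\big)
\]
of these numbers have $[\alpha]_v\notin\mathcal U$.
\end{itemize}
\end{thm}

A nonempty set has at least one element, so (a) contains the bound \eqref{FPbound}, with an error $O(\log n/n)$ in degree $n$. Explicit height bounds of that kind are due to Fili and Pottmeyer \cite{FPo}.

\subsection{The upper bound}
We need the following consequence of transference in the geometry of numbers.

\begin{lemma}\label{DifferentLemma}
The inverse different of a number field of degree $N$ contains $N$ elements which are linearly independent over $\QQ$ and whose complex conjugates all have absolute value at most $\sqrt N$.
\end{lemma}

\begin{proof}
Give the ring of integers $\Lambda$ the Euclidean norm $(\sum_\tau|\tau x|^2)^{1/2}$, where $\tau$ runs over the complex embeddings. By the inequality of arithmetic and geometric means, its first minimum is $\lambda_1(\Lambda)=\sqrt N$. The dual lattice $\Lambda^*$ is isometric to the inverse different. Banaszczyk's theorem \cite[Theorem 2.1]{Banaszczyk} states that $\lambda_1(\Lambda)\lambda_N(\Lambda^*)\leq N$ for every Euclidean lattice of rank $N$.
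\end{proof}

\begin{prop}\label{UpperProp}
For each $v\in S$ let $\sigma_v$ be a regular measure on $\PP^1(L_v)$. For $\alpha\in L_S$ of degree $n$, put
\[
u(\alpha)=m(\alpha)-n\sum_{v\in S}d_v\int p_{\sigma_v}\,d[\alpha]_v.
\]
For all $n\geq2$ and $u\in\RR$, the number of $\alpha\in L_S$ of degree $n$ with $u(\alpha)\leq u$ is at most
\[
\exp\Big((n+1)u+\frac12n^2\sum_{v\in S}d_vI(\sigma_v)+O(n\log n)\Big),
\]
where the implied constant may depend on the $\sigma_v$.
\end{prop}

\begin{proof}
By summing a geometric series, it suffices to count those $\alpha$ with $u-1<u(\alpha)\leq u$. For these we have $m(\alpha)=u+O(n)$.

Put $\sigma_v=\mu_v$ for $v\in\Sigma\setminus S$, so that $p_{\sigma_v}=0$ at these places. For each $v\in\Sigma$ take nodes $x_{v,i}$ and $\eta_v$ from Lemma~\ref{NodeLemma}. If $\alpha_1,\dots,\alpha_n$ are the conjugates of $\alpha$ in $L_v$, set
\[
W_v(z)=\prod_{j=1}^n\delta_{\eta_v}(z,\alpha_j).
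\]
Define the \emph{type} of $\alpha$ to be the list of integers
\[
k=\lceil m(\alpha)\rceil,\qquad k_{v,i}=\lceil\log W_v(x_{v,i})\rceil\quad(v\in\Sigma,\ 0\leq i\leq n).
\]
Each of these $O(n)$ integers ranges over $O(n\log n)$ values, so there are $e^{O(n\log n)}$ types. Fix a type that occurs, and let $\alpha$ be of that type. By Lemma~\ref{NodeLemma}(b), applied at each conjugate of $\alpha$,
\begin{equation}\label{TypeSum}
\sum_ik_{v,i}=-n^2\int p_{\sigma_v}\,d[\alpha]_v+O(n\log n).
\end{equation}

Let $C_0$ be a large constant. For $v\in\Sigma$ let $\Bcal_v$ be the box with radii
\[
r_{v,i}=\begin{cases}n^{C_0}\exp(k_{v,i})&\text{if }v\nmid\infty,\\ n^{C_0}\exp(k_{v,i}+k/D)&\text{if }v\mid\infty.\end{cases}
\]
These radii agree on conjugate nodes. By Lemma~\ref{VolumeLemma} and \eqref{TypeSum},
\begin{equation}\label{TotalVolume}
\sum_{v\in\Sigma}\log\vol\Bcal_v=(n+1)u+\frac12n^2\sum_{v\in S}d_vI(\sigma_v)+O(n\log n).
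\end{equation}
Let $\Lambda$ be the set of $G\in\Ocal_K[x]$ of degree at most $n$ which lie in $\Bcal_v$ for all finite $v\in S$. It is a lattice in a real vector space of dimension $R=D(n+1)$, and $\Bcal_\infty=\prod_{v\mid\infty}\Bcal_v$ is a symmetric convex body in that space. By the Chinese remainder theorem,
\begin{equation}\label{Covolume}
\covol\Lambda\geq e^{-O(n)}\prod_{v\in S,\ v\nmid\infty}(\vol\Bcal_v)^{-1}.
\end{equation}

By Minkowski's theorem in $K$, some nonzero scalar multiple $F$ of the minimal polynomial of $\alpha$ has $M_v(F)\leq1$ at all finite places and $M_v(F)\ll e^{k/D}$ at all archimedean places. By \eqref{Factorization}, $F\in\Lambda\cap\Bcal_\infty$ when $C_0$ is large. Hence there are at most $n|\Lambda\cap\Bcal_\infty|$ numbers of the given type.

We claim that $\Lambda\cap\Bcal_\infty$ contains $R$ linearly independent points. Let $\beta$ run through the $Dn$ elements of $K(\alpha)$ given by Lemma~\ref{DifferentLemma}, each multiplied by the discriminant of $K$. These elements lie in the inverse different of $K(\alpha)/K$. Put
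\[
G_\beta(x)=\Tr_{K(\alpha)/K}\Big(\beta\,\frac{F(x)}{x-\alpha}\Big).
\]
By Gauss's lemma $F(x)/(x-\alpha)$ has integral coefficients, so $G_\beta\in\Ocal_K[x]$.

At archimedean places the conjugates of $\beta$ are $O(\sqrt n)$. At a finite place $v\in S$ they are $O(1)$, because the completions of $K(\alpha)$ above $v$ embed in $L_v$ and so have bounded different. Thus for all $v\in\Sigma$ and $z\in L_v$,
\[
\|G_\beta(z)\|\leq n^{O(1)}M_v(F)\max_j\prod_{l\neq j}\delta(z,\alpha_l)\leq n^{O(1)}M_v(F)W_v(z).
\]
For large $C_0$, the set $\Lambda\cap\Bcal_\infty$ therefore contains all the $G_\beta$. It also contains the polynomials $\omega F$, where $\omega$ runs through a fixed integral basis of $K$. Since $\deg G_\beta<n$ and $G_\beta(\alpha)=\beta F'(\alpha)$, these $Dn+D$ polynomials are linearly independent over $\QQ$. This proves the claim.

The parallelepiped spanned by these points lies in $R\Bcal_\infty$ and contains a fundamental domain for $\Lambda$. The translates of this domain by $\Lambda\cap\Bcal_\infty$ are disjoint and lie in $(R+1)\Bcal_\infty$. Hence
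\[
|\Lambda\cap\Bcal_\infty|\leq(R+1)^R\,\frac{\vol\Bcal_\infty}{\covol\Lambda},
\]
and \eqref{TotalVolume} and \eqref{Covolume} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{FixedDegreeThm} (a) and (c)]
If $\sigma_v=\mu_v$ for all $v\in S$, then $u(\alpha)=m(\alpha)-nI_S$ by \eqref{ConstantPotential}. Proposition~\ref{UpperProp} gives (a).

For (c) we may assume that $\mathcal U$ is open. Let $\nu\neq\mu_v$ be a Galois-invariant probability measure on $\PP^1(L_v)$. Then $I(\nu)>I_v$, by uniqueness of the minimizer. As $p_\nu$ is lower semicontinuous, there is $\varepsilon>0$ such that $U=\{p_\nu>I_v+\varepsilon\}$ is a nonempty Galois-stable open set. The measure $\mu_v$ has full support, so its normalized restriction $\tau$ to $U$ is defined and regular. We have
\[
\int p_\tau\,d\nu=\int p_\nu\,d\tau>I_v+\varepsilon .
\]
Since $p_\tau$ is continuous, the inequality $\int p_\tau\,d\nu>I_v+\varepsilon$ is an open condition on $\nu$. The Galois-invariant probability measures outside $\mathcal U$ form a compact set. It therefore suffices to fix $\tau$ and $\varepsilon$, and to count the $\alpha$ with $\int p_\tau\,d[\alpha]_v>I_v+\varepsilon$.

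Take $\sigma_v=(1-t)\mu_v+t\tau$ with $0<t<1$, and keep the minimizing measures at the other places. By \eqref{ConstantPotential},
\[
I(\sigma_v)=I_v+t^2(I(\tau)-I_v),\qquad u(\alpha)\leq m-nI_S-nd_vt\varepsilon .
\]
Proposition~\ref{UpperProp} gives the required bound with $c=d_v\big(t\varepsilon-\frac12t^2(I(\tau)-I_v)\big)$, which is positive for small $t$.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem~\ref{FixedDegreeThm} (b)]
At each $v\in\Sigma$ use the nodes attached to $\mu_v$. Let $r>0$ be a parameter, and put $r_v=r$ for $v\mid\infty$ and $r_v=1$ for finite $v\in S$. For $v\in S$ let $F_v$ be the polynomial given by Lemma~\ref{SplitLemma} for the radius $r_v$. For $v\in\Sigma\setminus S$ put $F_v=0$.

Fix a prime $\mathfrak w$ of $K$ outside $S$, and choose a monic $P\in\Ocal_K[x]$ of degree $n$ which is irreducible modulo $\mathfrak w$. Let $\mathcal F$ be the set of $F\in K[x]$ of degree at most $n$ such that
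\begin{itemize}
\item $F\in F_v+\Bcal_v(r_v)$ for all $v\in\Sigma$;
\item $F$ is integral at all finite places outside $S$, and $F\equiv P\pmod{\mathfrak w}$.
\end{itemize}

By strong approximation, the conditions at the finite places define a coset of a lattice $\Lambda$, and
\[
\covol\Lambda=e^{O(n)}\prod_{v\in S,\ v\nmid\infty}(\vol\Bcal_v(1))^{-1}.
\]
Each of the monomials $1,x,\dots,x^n$ has $\|\cdot\|\leq1$ everywhere. So $\Lambda$ contains all polynomials of degree at most $n$ with coefficients in $\mathfrak w$. It follows that $\Lambda$ has a fundamental domain inside $\prod_{v\mid\infty}\Bcal_v(C_1n)$, for a constant $C_1$.

Suppose that $r\geq2C_1n$. Then the translates of this domain by $\mathcal F$ cover $\prod_{v\mid\infty}(F_v+\Bcal_v(r/2))$. By Lemma~\ref{VolumeLemma},
\begin{equation}\label{FamilySize}
\log|\mathcal F|\geq D(n+1)\log r+\tfrac12I_Sn^2-O(n\log n).
\end{equation}

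The congruence makes each $F\in\mathcal F$ irreducible of degree $n$, and its roots lie in $L_S$ by Lemma~\ref{SplitLemma}. That lemma also bounds $M_v(F)$ for $v\in S$. For $v\in\Sigma\setminus S$, the measure $M_v(F)$ is at most the Euclidean norm of the coefficients. This norm is the quadratic mean of $|F|$ over the $(n+1)$-th roots of unity, so $M_v(F)\leq r$. At the remaining places $M_v(F)\leq1$. Thus $M_v(F)\leq R_v$ for all $v$, where the $R_v$ are independent of $F$, equal $1$ outside $\Sigma$, and satisfy
\[
\sum_vd_v\log R_v\leq D\log r+nI_S+C_2\log n
\]
for a constant $C_2$. Choose $r$ so that the right side equals $m$. If $C$ is large, the hypothesis of (b) ensures that $r\geq2C_1n$. Every root $\alpha$ of a member of $\mathcal F$ then has $m(\alpha)\leq m$.

It remains to allow for proportional polynomials. If $F$ and $aF$ belong to $\mathcal F$, then $|a|_v\leq R_v/M_v(F)$ for all $v$, and $\prod_v(R_v/M_v(F))^{d_v}\leq e^m$. The usual count of the elements of $K$ in an adelic parallelotope \cite[Ch.~V, \S1]{Lang} shows that there are $O(e^m)$ such $a$. Hence $N(n,m)\gg e^{-m}|\mathcal F|$. Substituting $D\log r=m-nI_S-C_2\log n$ in \eqref{FamilySize} gives (b).
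\end{proof}

\subsection{Summing over the degree}

\begin{proof}[Proof of Theorem~\ref{GeneralThm}]
The elements of $K$ contribute $e^{O(m)}$ to $N(m)$. By Theorem~\ref{FixedDegreeThm}(a), $N(n,m)=0$ unless $n=O(m)$. In that range,
\begin{equation}\label{Gaussian}
N(n,m)\leq\exp\bigg(\frac{m^2}{2I_S}-\frac{I_S}{2}\Big(n-\frac m{I_S}\Big)^2+O(m\log m)\bigg).
\end{equation}
Summing over $n$ gives the upper bound for $N(m)$. For the lower bound, apply Theorem~\ref{FixedDegreeThm}(b) with $n=\lfloor(m-2C\log m)/I_S\rfloor$, which satisfies its hypothesis for large $m$.

Let $C_3$ be a large constant. The estimate just proved shows that $N(m-C_3\log m)=o(N(m))$. By \eqref{Gaussian}, the degrees with $|n-m/I_S|>C_3\sqrt{m\log m}$ also contribute $o(N(m))$. All the remaining numbers satisfy
\[
h(\alpha)=\frac{m(\alpha)}{Dn}=\frac{I_S}{D}+O\Big(\sqrt{\log m/m}\Big).
\]
For the last assertion, use \eqref{Gaussian} when $n<m/2I_S$ and Theorem~\ref{FixedDegreeThm}(c) when $n\geq m/2I_S$.
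\end{proof}

\begin{proof}[Proof of Corollary~\ref{HeightCor}]
Here $K=\QQ$. Suppose that $B\geq I_S$, put $m=Bn+C\log n$, and let $n\to\infty$. Fix $\varepsilon>0$ and neighborhoods of the $\mu_v$. By the three parts of Theorem~\ref{FixedDegreeThm}, all but a proportion $o(1)$ of the numbers counted by $N(n,m)$ have $|h(\alpha)-B|<\varepsilon$ and have each $[\alpha]_v$ in the given neighborhood. A diagonal argument produces the required sequence.

Conversely, suppose that $[\alpha_k]_v\to\mu_v$ for all $v\in S$. The function $\log^+|x|_v=-\log\delta(x,\infty)$ is nonnegative and lower semicontinuous. Therefore
\[
\liminf_kh(\alpha_k)\geq\sum_{v\in S}\liminf_k\int\log^+|x|_v\,d[\alpha_k]_v\geq\sum_{v\in S}p_{\mu_v}(\infty)=I_S.\qedhere
\]
\end{proof}

\section{Totally positive integers of bounded trace}

In this section $K=\QQ$ and $S=\{\infty\}$, and we write $[\alpha]$ for $[\alpha]_\infty$. The upper bound in Theorem~\ref{TraceThm} will come from Proposition~\ref{UpperProp}. The lower bound needs a separate construction, because the polynomials must be monic.

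\subsection{Perturbed Laguerre polynomials}
Let $\Lag_k$ be the Laguerre polynomial of degree $k$, normalized by $\Lag_k(0)=1$. We use the following classical facts \cite[\S3.3, \S5.1, \S7.21]{Szego}. The leading coefficient of $\Lag_k$ is $(-1)^k/k!$. Its zeros are positive and interlace those of $\Lag_{k+1}$; their sum is $k^2$ and the sum of their reciprocals is $k$. We have $|\Lag_k(y)|\leq e^{y/2}$ for $y\geq0$, and
\begin{align}
(k+1)\Lag_{k+1}&=(2k+1-y)\Lag_k-k\Lag_{k-1},\label{Recurrence}\\
y\Lag_k'&=(k+1)\Lag_{k+1}-(k+1-y)\Lag_k.\label{Derivative}
\end{align}
Finally, $\phi=y^{1/2}e^{-y/2}\Lag_k(y)$ satisfies $\phi''+Q\phi=0$, where
\[
Q(y)=\frac{2k+1}{2y}+\frac1{4y^2}-\frac14 .
\]
The zeros of $\Lag_k$ lie in $[1/k,4k]$. The lower bound follows from the sum of their reciprocals, and the upper bound from the row sums of the tridiagonal matrix defined by \eqref{Recurrence}.

\begin{lemma}\label{LaguerreLemma}
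Let $n$ be large, and let $y$ be either $0$ or a zero of $\Lag_{n-1}$. Put $a_j=\Lag_{n-j}(y)/\Lag_n(y)$. Then
\begin{itemize}
\item[{\bf (a)}] $|a_j|\leq n^3$ for $0\leq j\leq n$;
\item[{\bf (b)}] $|a_j|\leq(5/2)^j$ for $0\leq j\leq\sqrt n$;
\item[{\bf (c)}] $|a_j|\leq j-1+o(1)$ as $n\to\infty$, for each fixed $j\geq2$, uniformly in $y$.
\end{itemize}
\end{lemma}

\begin{proof}
If $y=0$ then every $a_j$ equals $1$. So let $\Lag_{n-1}(y)=0$.

For (a), take $k=n-1$ in the differential equation. On $(0,4k]$ the function $Q$ is decreasing and at least $1/8k$. Hence $H=\phi^2+(\phi')^2/Q$ has $H'=-Q'(\phi')^2/Q^2\geq0$ there. Since the reciprocals of the zeros sum to $k$, we have $\Lag_k(1/2k)\geq1/2$, and so $H(1/2k)\gg1/n$. It follows that $\phi'(y)^2=Q(y)H(y)\gg n^{-2}$. By \eqref{Derivative},
\[
e^{-y/2}|\Lag_n(y)|=y^{1/2}|\phi'(y)|/n\gg n^{-5/2},
\]
which proves (a).

Put $\theta=1-y/2n\in[-1,1]$. We have $a_0=1$ and $a_1=0$. By \eqref{Recurrence},
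\[
a_{j+1}=(2\theta+o(1))a_j-(1+o(1))a_{j-1}
\]
uniformly for $1\leq j\leq\sqrt n$. Since $2\cdot\frac52+1<(\frac52)^2$, induction gives (b). For fixed $j\geq2$ the recurrence gives $a_j=-U_{j-2}(\theta)+o(1)$, where $U_{j-2}$ is the Chebyshev polynomial of the second kind. As $|U_{j-2}|\leq j-1$ on $[-1,1]$, we obtain (c).
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{TraceThm}]
Let $t$ be the largest even integer not exceeding $T$. Put
\[
n=\lfloor T/e-8\log T\rfloor,\qquad b=t/n^2,\qquad w_k=k!\,b^k,\qquad \ell_k(x)=(-1)^kw_k\Lag_k(x/b).
\]
Each $\ell_k$ is monic of degree $k$, and $\ell_n=x^n-tx^{n-1}+\cdots$. We have $nb/e=1+(8\log T+O(1))/n$. For large $T$, Stirling's formula therefore gives $w_n\geq n^7$ and
\begin{equation}\label{Stirling}
\log(w_n/w_k)=k\log(n/k)+O(\log n)\qquad(0\leq k\leq n),
\end{equation}
where the first term on the right is $0$ for $k=0$.

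Put $J=\lfloor\sqrt n\rfloor$. For $j\leq J$ we have $w_{n-j}/w_n=(e+o(1))^{-j}$. The sequence $w_k$ is log-convex, so for $k\leq n-J$ we have $w_k\leq\max\{w_0,w_{n-J}\}\leq n^{-7}w_n$.

Let $\xi$ be $0$ or a zero of $\ell_{n-1}$. Use Lemma~\ref{LaguerreLemma}(a) for $j>J$. For $j\leq J$ use parts (b) and (c) with dominated convergence, which applies since $5/2<e$. We obtain, uniformly in $\xi$,
\[
\sum_{k=0}^{n-2}\frac{|\ell_k(\xi)|}{|\ell_n(\xi)|}\leq\sum_{j\geq2}(j-1)e^{-j}+o(1)=\frac1{(e-1)^2}+o(1)<\frac12 .
\]

Now consider the real polynomials
\[
f=\ell_n+\sum_{k=0}^{n-2}c_k\ell_k,\qquad|c_k|\leq1+X_k,\qquad X_k=n^{-5}w_n/w_k.
\]
The last inequality and Lemma~\ref{LaguerreLemma}(a) give $|f(\xi)-\ell_n(\xi)|\leq(\frac12+\frac1n)|\ell_n(\xi)|$. By interlacing, $f$ alternates in sign at the $n$ points $\xi$ and is negative at the largest of them. Since $f$ is monic, it has $n$ positive roots. Their sum is $t$.

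Choose $c_{n-2},\dots,c_0$ in this order, so that the coefficients of $x^{n-2},\dots,x$ in $f$ are even integers and the constant term is congruent to $2$ modulo $4$. For $k\geq1$ there are at least $\lfloor1+X_k\rfloor\geq X_k$ choices of $c_k$. There are at least $X_0/4$ choices of $c_0$, since $X_0\geq n^2$. Each resulting $f$ is an Eisenstein polynomial, and so is the minimal polynomial of a totally positive algebraic integer of trace $t$. By \eqref{Stirling}, the logarithm of the number of these polynomials is at least
\[
\sum_{k=1}^{n-2}k\log\frac nk-O(n\log n)=\frac{n^2}4-O(n\log n)=\frac{T^2}{4e^2}-O(T\log T).\qedhere
\]
\end{proof}

\subsection{The upper bound and the limiting distribution}
For a compactly supported measure $\sigma$ on $\RR$, put
\[
V_\sigma(x)=\int\log|x-y|\,d\sigma(y),\qquad E(\sigma)=\int V_\sigma\,d\sigma .
\]
The measure $\rho$ is regular. Its Cauchy transform is $(1-\sqrt{1-4e/z})/2e$, and $V_\rho(0)=0$. It follows that
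\begin{equation}\label{MP}
V_\rho(x)=\frac x{2e}\ \text{ on }[0,4e],\qquad V_\rho(x)<\frac x{2e}\ \text{ for }x>4e,\qquad E(\rho)=\frac12 .
\end{equation}

\begin{proof}[Completion of the proof of Theorem~\ref{TraceThm}]
Let $\sigma$ be regular and compactly supported in $\RR$. Put
\[
\Psi_\sigma(\nu)=\int V_\sigma\,d\nu-\tfrac12E(\sigma),\qquad\lambda=\int\log^+|x|\,d\sigma .
\]
Then $p_\sigma=\log^+|x|+\lambda-V_\sigma$ and $I(\sigma)=2\lambda-E(\sigma)$. If $\alpha$ is a totally real algebraic integer of degree $n$, then in the notation of Proposition~\ref{UpperProp} we have $u(\alpha)=n\int V_\sigma\,d[\alpha]-n\lambda$. For $n\geq2$ and $s\in\RR$, the number of such integers with $\Psi_\sigma([\alpha])\leq s$ is therefore at most
\begin{equation}\label{IntegerCount}
\exp\big(n(n+1)s+O_\sigma(n\log n)\big).
\end{equation}

Suppose that $\alpha$ is totally positive of trace at most $T$. Its norm is at least $1$, so $n\leq T$. By \eqref{MP}, $\Psi_\rho([\alpha])\leq\frac T{2en}-\frac14$. By \eqref{IntegerCount}, the number of such $\alpha$ of degree $n$ is at most
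\[
\exp\Big(\frac{T^2}{4e^2}-\frac14\Big(n-\frac Te\Big)^2+O(T\log T)\Big),
\]
a bound which is trivial for $n=1$. Together with the lower bound, this proves the count and the assertion about the degree.

Let $\mathcal P_a$ be the set of probability measures on $[0,\infty)$ of mean at most $a$. It is weakly compact. Each $\Psi_\sigma$ is continuous on it, because $V_\sigma$ is continuous and grows logarithmically. We claim that if $\nu\in\mathcal P_e$ satisfies $\Psi_\sigma(\nu)\geq\frac14$ for all $\sigma$ as above, then $\nu=\rho$.

Taking $\sigma=\rho$ and using \eqref{MP}, we find that $\nu$ is supported in $[0,4e]$ and that $\int V_\rho\,d\nu=\frac12$. Next let $\tau$ be normalized Lebesgue measure on a bounded interval, and take $\sigma=(1-t)\rho+t\tau$ with $t\to0^+$. Then
\[
\Psi_\sigma(\nu)=\frac14+t\int(V_\nu-V_\rho)\,d\tau+O(t^2),
\]
so the integral is nonnegative. The function $V_\nu-V_\rho$ is upper semicontinuous, and hence it is nonnegative on all of $\RR$. Integrating against $\nu$ gives $E(\nu)\geq\frac12$, so that $E(\nu-\rho)=E(\nu)-\frac12\geq0$. The difference of two distinct compactly supported probability measures of finite energy has $E<0$ by \cite[Lemma I.1.8]{ST}. This proves the claim.

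Let $\mathcal U$ be an open neighborhood of $\rho$. By the claim and compactness, there are $\varepsilon>0$ and finitely many measures $\sigma$ such that every $\nu\in\mathcal P_{e+\varepsilon}\setminus\mathcal U$ satisfies $\Psi_\sigma(\nu)<\frac14-\varepsilon$ for one of them. We may restrict attention to $\alpha$ of degree $T/e+O(\sqrt{T\log T})$, and these have $[\alpha]\in\mathcal P_{e+\varepsilon}$ for large $T$. By \eqref{IntegerCount}, at most $\exp((\frac14-\varepsilon+o(1))T^2/e^2)$ of them have $[\alpha]\notin\mathcal U$. This is a proportion $o(1)$ of the total.
\end{proof}

\end{document}
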